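\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}{Definition}[section]
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\title{Fitting quotients of finitely presented nilpotent-by-polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that a finitely presented nilpotent-by-polycyclic group is virtually nilpotent-by-(nilpotent of class at most 2) and has finite virtual first Betti number. Both conclusions hold for every nilpotent-by-polycyclic quotient of a finitely presented soluble, or amenable, group.
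\end{abstract}

\section{Introduction}

Brookes, Roseblade and Wilson \cite{BRW} proved that finitely presented abelian-by-polycyclic groups are virtually metanilpotent, and Brookes \cite{Br} went on to prove that their Fitting quotients are virtually nilpotent of class at most 2. Groves and Strebel \cite{GS} realized every finitely generated nilpotent group of class 2 as such a quotient. The theorems of \cite{BRW} and \cite{Br} require the kernel to be abelian and the group itself to be finitely presented. Here we remove both requirements.

\begin{Thm}
Let $\tilde G$ be a group of type $\mathrm{FP}_2$, for instance a finitely presented group, which is amenable or satisfies a non-trivial law. Let $G$ be a virtually nilpotent-by-polycyclic quotient of $\tilde G$. Then $G$ has a subgroup of finite index which is an extension of a nilpotent group by a nilpotent group of class at most 2.
\end{Thm}

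This applies to every finitely presented soluble group $\tilde G$, and one may take $G=\tilde G$ whenever $\tilde G$ is finitely presented and metanilpotent. Together with \cite{GS}, it determines up to commensurability the polycyclic Fitting quotients of \emph{all} finitely presented groups.

\begin{Cor}\label{fitting}
A virtually polycyclic group is commensurable with the Fitting quotient of a finitely presented group if and only if it is virtually nilpotent of class at most 2.
\end{Cor}

Bridson and Kochloukova \cite{BK} conjectured that finitely presented soluble groups have finite virtual first Betti number, and proved this for groups which are virtually nilpotent-by-abelian. We obtain it for nilpotent-by-polycyclic groups.

\begin{Cor}\label{betti}
If $G$ is as in the Theorem, then $\dim H_1(H;\QQ)$ is bounded as $H$ runs over the subgroups of finite index in $G$.
\end{Cor}

Suppose that $N$ is a nilpotent normal subgroup of a finitely presented group $G$ and that $Q=G/N$ is polycyclic. If $Q$ is abelian, the theorem of Bieri and Strebel \cite{BS} shows that $G/N'$ is finitely presented, and questions about $G$ can be passed to $G/N'$. We know of no such result for general $Q$. The arguments of \cite{BRW} and \cite{Br} start from the finite generation of the exterior square of the abelian kernel, and this is not available for $A=N/N'$. Brookes and Groves \cite{BG2} suggest that their refinement of Brookes's theorem should extend to quotients of finitely presented groups without free subgroups of rank 2. Our method does not reach all groups without free subgroups, and it does not show that $G/N'$ is finitely presented.

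The proof uses finite presentation only through an inequality of Wilson \cite{Wi}: the mod $p$ homology in degree one of a subgroup of finite index is at most a constant times the square root of the index. The plan of setting this inequality against the size of the module $A$ goes back to the work of Groves and Wilson \cite{GW} on metanilpotent groups. We attach to $A$ an exponent $\alpha(Q;A)$, which the inequality bounds by $1/2$, and show that this bound alone forces the conclusion. Section \ref{lower} gives lower bounds for the exponent by way of Iwasawa algebras. An induction on Hirsch length then leaves two cases. One is settled by Dirichlet's unit theorem. In the other $Q$ is nilpotent of class 3, and we need a strict form, proved in Section \ref{three}, of the Bernstein-type inequality which Brookes \cite{Br} found for quantum tori. The theorems of \cite{BRW} and \cite{Br} quoted above are not used, and so are proved again.

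\section{Finite presentations and coinvariants}

\subsection{Conventions}
Throughout, $Q$ is a virtually polycyclic group of Hirsch length $h(Q)$ and $A$ is a finitely generated right $\ZZ Q$-module. We write $Q^e$ for the subgroup generated by the $e$th powers; it has finite index. A group acts \emph{nilpotently} on a module if some power of its augmentation ideal annihilates the module.

We use freely the elementary theory of polycyclic and nilpotent groups \cite{LR} and the fact that $\ZZ Q$ is Noetherian. A crossed product $R*T$ of a Noetherian domain $R$ with a poly-$\ZZ$ group $T$ is a Noetherian domain and, for $S$ normal in $T$, the non-zero elements of $R*S$ form a left and right Ore set in it \cite{MR}. We also need three deeper results.
\begin{enumerate}[(R1)]
\item Every finitely generated $\ZZ Q$-module is residually finite (Jategaonkar \cite{Ja}, Roseblade \cite{Ro76}).
\item For each prime $p$ the group $Q$ is virtually \emph{$p$-nilpotent}, where a group is $p$-nilpotent if all its finite quotients have normal $p$-complements. If $Q$ is $p$-nilpotent, the augmentation ideal of $\Fp Q$ has the Artin--Rees property (Roseblade; see \cite[\S 11.2]{Pa}).
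\item Let a group act on a finitely generated free abelian group $B$, and let $B_0$ be the subgroup of elements with finite orbits. If $\fq$ is an invariant prime ideal of $\ZZ B$ with $B\cap(1+\fq)=1$, then $\fq=(\fq\cap\ZZ B_0)\ZZ B$ (Roseblade \cite[Theorem D]{Ro78}).
\end{enumerate}
The last is stated in \cite{Ro78} for coefficients in a field. Apply it over $\Fp$ or $\QQ$, according to the characteristic of $\ZZ B/\fq$.

\subsection{The exponent of a module}
\begin{defin}
The \emph{exponent} $\alpha(Q;A)$ is the infimum of the numbers $\beta\ge0$ such that, for each prime $p$, the ratio
\[
\dim_{\Fp}(A\otimes_{\ZZ U}\Fp)\big/\,|Q:U|^{\beta}
\]
is bounded as $U$ runs over the subgroups of finite index in $Q$.
\end{defin}
The exponent does not increase when we pass to a quotient of $A$, restrict to a subgroup of finite index in $Q$, or factor out a normal subgroup of $Q$ which acts trivially. We shall make these changes without further comment.

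The next proposition is in essence Wilson's inequality \cite{Wi}.

\begin{prop}\label{wilson}
Let $\tilde G$ be as in the Theorem, let $G$ be a quotient of $\tilde G$, and let $N$ be a normal subgroup of $G$ with $Q=G/N$ poly-$\ZZ$. Then $A=N/N'$ is a finitely generated $\ZZ Q$-module and $\alpha(Q;A)\le1/2$.
\end{prop}
\begin{proof}
The module is finitely generated because $G$ is finitely generated and $Q$ is finitely presented. As $\tilde G$ has type $\mathrm{FP}_2$, there is a number $b\geq1$ such that $\dim H^2(\tilde H;\Fp)\le b|\tilde G:\tilde H|$ for all subgroups $\tilde H$ of finite index. Put $d=\dim H_1(\tilde H;\Fp)$. The pro-$p$ completion of $\tilde H$ has a minimal presentation with $d$ generators and at most $\dim H^2(\tilde H;\Fp)$ relators. So if $d^2>4b|\tilde G:\tilde H|$, it is a Golod--Shafarevich group. In that case it contains a non-abelian free pro-$p$ group \cite{Ze}, so that $\tilde H$ satisfies no law, and $\tilde H$ is not amenable \cite{Er}. Hence $d^2\le4b|\tilde G:\tilde H|$.

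Now let $U$ have finite index in $Q$, with preimages $H$ in $G$ and $\tilde H$ in $\tilde G$. The sequence
\[
H_2(U;\Fp)\longrightarrow A\otimes_{\ZZ U}\Fp\longrightarrow H_1(H;\Fp)
\]
is exact. Its last term has dimension at most $d$. Its first has dimension at most $h(Q)^2$, since $U$ is poly-$\ZZ$. The result follows.
\end{proof}

The Theorem will be deduced from the following statement about modules, which is proved in Section \ref{proof}.

\begin{thm}\label{modules}
Let $A$ be a finitely generated module for a virtually polycyclic group $Q$.
\begin{enumerate}[(i)]
\item If $\alpha(Q;A)\le1/2$, then $\gamma_3(Q_0)$ acts nilpotently on $A$ for some subgroup $Q_0$ of finite index.
\item If $\alpha(Q;A)<1/2$, then $\gamma_2(Q_0)$ acts nilpotently on $A$ for some subgroup $Q_0$ of finite index.
\end{enumerate}
\end{thm}

The groups of \cite{GS} with $Q$ torsion-free and non-abelian therefore have exponent exactly $1/2$, and the inequality in (ii) cannot be weakened.

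\section{Lower bounds for the exponent}\label{lower}

\subsection{Modules of prime characteristic}
\begin{prop}\label{grade}
Suppose that $Q$ is infinite, that $S$ is a poly-$\ZZ$ normal subgroup of $Q$, and that $pA=0$ for a prime $p$. If $A$ is not a torsion $\Fp S$-module, then $\alpha(Q;A)\ge h(S)/h(Q)$.
\end{prop}
\begin{proof}
We may assume that $Q/S$ is poly-$\ZZ$. Put $h=h(Q)$ and $\Lambda=\Fp Q$. Inverting the non-zero elements of $\Fp S$ gives a crossed product $\Lambda'$ of a division ring with $Q/S$. This is Noetherian, of global dimension at most $h-h(S)$ \cite[\S 7.5]{MR}, and $A'=A\otimes_\Lambda\Lambda'$ is non-zero. If $j$ is the projective dimension of $A'$, then $\Ext^j_{\Lambda'}(A',\Lambda')\ne0$. Since $\Ext$ commutes with this localization,
\[
E=\Ext^j_\Lambda(A,\Lambda)\ne0\qquad\text{and}\qquad j\le h-h(S).
\]
The left $\Lambda$-module $E$ is finitely generated, so by (R1) it has a non-zero finite quotient.

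Replacing $Q$ by a subgroup of finite index replaces $E$ by its restriction. So by (R2) we may assume that $Q$ is $p$-nilpotent and acts trivially on this finite quotient. The pro-$p$ completion $P$ of $Q$ is then isomorphic to a Sylow subgroup of the profinite completion, and so has a series with $h$ factors $\ZZ_p$. After passing to the preimage of an open normal subgroup of $P$, we may assume that $P$ is uniform of dimension $h$.

Let $\fa$ be the augmentation ideal of $\Lambda$ and let $\Omega=\Fp[[P]]$ be the $\fa$-adic completion. By the Artin--Rees property $\Omega$ is flat over $\Lambda$ on both sides, and $\hat A=A\otimes_\Lambda\Omega$ is the completion of $A$. As $E\neq\fa E$,
\[
\Ext^j_\Omega(\hat A,\Omega)=\Omega\otimes_\Lambda E\ne0 .
\]
The graded ring $\gr\Omega$ is a polynomial ring in $h$ variables \cite[Theorem 7.24]{DDMS}. The least degree in which $\Ext^*_\Omega(\hat A,\Omega)$ is non-zero equals $h$ minus the Krull dimension of $\gr\hat A$ (see \cite[\S 5]{AB}). That dimension is therefore at least $h-j\ge h(S)$, and there is $\varepsilon>0$ with
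\[
\dim_{\Fp}A/A\fa^n\ge\varepsilon n^{h(S)}\qquad\text{for all }n\geq 1.
\]
Take $n=p^m$ and $U=Q^n$. Then $U$ acts trivially on $A/A\fa^n$, because $g^n-1=(g-1)^n$ for $g\in Q$. Also $|Q:U|\le n^h$, because $Q$ is poly-$\ZZ$. Letting $m$ tend to infinity gives the result.
\end{proof}

\subsection{Specialization}
The next two lemmas are forms of the generic freeness arguments of Hall and Roseblade (see \cite{Ro73}). We prove them in the form needed here.

\begin{lemma}\label{series}
Let $E$ be a normal subgroup of $Q$ and let $A_0$ be a finitely generated $\ZZ E$-submodule of $A$. Then $A/A_0$ has a well-ordered ascending series of $\ZZ E$-submodules whose factors are $Q$-conjugates of finitely many finitely generated $\ZZ E$-modules.
\end{lemma}
\begin{proof}
Use induction on the length of a series from $E$ to $Q$ with finite or infinite cyclic factors, and let $H$ be the last proper term. If $Q/H$ is finite, then $A$ is finitely generated over $\ZZ H$ and the inductive hypothesis applies.

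Otherwise $Q=H\langle t\rangle$. Choose a finitely generated $\ZZ H$-submodule $A_1\supseteq A_0$ which generates $A$. Adjoin to it in turn $A_1t,A_1t^2,\dots$ and then $A_1t^{-1},A_1t^{-2},\dots$. The resulting factors are conjugates of the quotients of $A_1$ by
\[
A_1\cap(A_1t^{-1}+\dots+A_1t^{-n})\quad(n\ge1)\qquad\text{and by}\qquad A_1\cap\sum\nolimits_{i>0}A_1t^i .
\]
By the maximal condition there are only finitely many of these quotients. Apply the inductive hypothesis to them and to $A_1/A_0$.
\end{proof}

\begin{lemma}\label{generic}
Let $V\le E$ be normal subgroups of $Q$ with $V$ abelian, and let $R$ be the quotient of $\ZZ V$ by a $Q$-invariant prime ideal which annihilates $A$. Let $A_0$ be a finitely generated $\ZZ E$-submodule of $A$. There is a non-zero $\mu\in R$ with the following property. If $\fm$ is a maximal ideal of $R$ containing no $Q$-conjugate of $\mu$, then $A_0/A_0\fm$ embeds in $A/A\fm$, and its dimension over $R/\fm$ is the rank of $A_0$ over $R$.
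\end{lemma}
\begin{proof}
Apply Lemma \ref{series} to the pair $E\le Q$ and then to the pair $V\le E$. We find that $A_0$ and $A/A_0$ have ascending series whose factors are conjugates of finitely many finitely generated $R$-modules. Choose $\mu\neq0$ so that these finitely many modules become free over $R[\mu^{-1}]$. For $\fm$ as in the statement, the localizations of $A_0$ and $A/A_0$ at $\fm$ are free over $R_\fm$. Both assertions follow.
\end{proof}

Recall that a finitely generated commutative domain has zero Jacobson radical and that its residue fields at maximal ideals are finite.

\begin{cor}\label{central}
Let $C$ be a central subgroup of infinite index in $Q$ and let $\fz$ be a prime ideal of $\ZZ C$ which annihilates $A$. Suppose that $S\ge C$ is normal in $Q$ and that some $a\in A$ has annihilator $\fz\ZZ S$ in $\ZZ S$. Then
\[
\alpha(Q;A)\ge h(S/C)/h(Q/C).
\]
\end{cor}
\begin{proof}
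Apply Lemma \ref{generic} with $V=C$, $E=S$ and $A_0=a\ZZ S$. It gives a maximal ideal $\fm\supseteq\fz$ of $\ZZ C$ such that the image $\bar a$ of $a$ in $A/A\fm$ has annihilator $\fm\ZZ S$. Let $p$ be the characteristic of $\ZZ C/\fm$. The subgroup $C_0=C\cap(1+\fm)$ has finite index in $C$ and acts trivially on $A/A\fm$.

Choose a characteristic poly-$\ZZ$ subgroup $S_0$ of finite index in $S/C_0$. It meets the finite group $C/C_0$ trivially, so $\bar a$ has zero annihilator in $\Fp S_0$. Now apply Proposition \ref{grade} to the $Q/C_0$-module $A/A\fm$.
\end{proof}

\section{Modules of exponent at most one half}

\subsection{Plinths}
By a \emph{plinth} of $Q$ we mean a non-trivial free abelian normal subgroup $V$ such that $Q/C_Q(V)$ is abelian and $V\otimes\QQ$ is irreducible for every subgroup of finite index. Each non-trivial free abelian normal subgroup of $Q$ contains a plinth of some subgroup of finite index. To see this, take a non-trivial subgroup of least rank whose normalizer has finite index, and use Mal'cev's theorem that irreducible soluble linear groups are virtually abelian.

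A plinth $V$ can be identified with an additive subgroup of the ring of integers of a number field of degree $h(V)$, in such a way that $Q$ acts through multiplication by units. So Dirichlet's theorem gives
\begin{equation}\label{dirichlet}
h(Q/C_Q(V))<h(V).
\end{equation}
The following is Theorem E of Roseblade \cite{Ro73}; we include a short proof.

\begin{lemma}\label{plinth}
Let $V$ be a plinth of $Q$, let $R$ be $\ZZ V$ or $\Fp V$, and let $0\ne\mu\in R$. Some maximal ideal of $R$ contains no conjugate of $\mu$.
\end{lemma}
\begin{proof}
Reducing modulo a suitable prime, we may assume that $R=\Fp V$. Embed the number field in $\QQ_\ell$ for some prime $\ell\ne p$. Then $V\subseteq\ZZ_\ell$ and $Q$ acts through $\ZZ_\ell^\times$. A primitive $\ell^n$th root of unity $\zeta\in\overline{\mathbb F}_p$ defines a homomorphism $R\to\overline{\mathbb F}_p$ by $v\mapsto\zeta^v$. If $\mu=\sum c_vv$, this sends each conjugate of $\mu$ to a sum $\sum c_v\xi^v$, where $\xi$ is again a primitive $\ell^n$th root of unity.

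There is a number $k$, independent of $n$, such that $\xi$ has degree $\ell^{n-k}$ over $\Fp(\xi^{\ell^{n-k}})$ whenever $n\ge k$. Take $n$ so large that the elements of the support of $\mu$ are distinct modulo $\ell^{n-k}$. Then none of the sums vanishes, and the kernel of the homomorphism is the required ideal.
\end{proof}

\subsection{Induced modules}
\begin{lemma}\label{induced}
If there is a non-zero homomorphism from $A$ to a module induced from a subgroup of infinite index in $Q$, then $\alpha(Q;A)>1/2$.
\end{lemma}
\begin{proof}
We use induction on $h(Q)$. Let $\phi\colon A\to M\otimes_{\ZZ H}\ZZ Q$ be the homomorphism. Some element of $\phi(A)$ has a non-zero component in $M\otimes1$. For a subgroup $Q_1$, the sum of the components $M\otimes g$ with $g\in Q_1$ is induced from $H\cap Q_1$. Projecting onto it, we may replace $Q$ by any subgroup $Q_1$ of finite index. We may also take $M$ to be finitely generated and then, by (R1), replace it by a finite quotient.

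Suppose that $H$ contains an infinite normal subgroup $K$ of $Q$. With $M$ finite, some $K^e$ acts trivially on $M$ and hence on the induced module. The result then follows by induction, applied to $Q/K^e$ and $\phi(A)$.

We may assume that $Q$ has a plinth $V$. If $HV$ has infinite index, regard the module as induced from $HV$ and apply the last paragraph with $K=V$. Otherwise we may assume that $Q=HV$. Then $H\cap V$ is normal in $Q$ and has infinite index in $V$, so it is trivial. The subgroup $C_H(V)$ is also normal in $Q$, so we may assume that it is finite. By \eqref{dirichlet}, $h(Q/V)=h(H)<h(V)$.

As a $V$-module the induced module is $M\otimes_{\ZZ}\ZZ V$, with $M$ finite. Multiplying $\phi(A)$ by a suitable integer, we get a non-zero quotient of $A$ which embeds in a free $\Fp V$-module for some $p$. Proposition \ref{grade} gives $\alpha(Q;A)\ge h(V)/h(Q)>1/2$.
\end{proof}

\subsection{Abelian normal subgroups}
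\begin{lemma}\label{support}
Suppose that $\alpha(Q;A)\le1/2$ and let $B$ be an abelian normal subgroup of $Q$. The support of $A$ over $\ZZ B$ has only finitely many minimal primes, and some product of these, with repetitions, annihilates $A$.
\end{lemma}
\begin{proof}
Let $\fq$ be minimal in the support. For $a\in A$, any conjugate of $\fq$ in the support of $a\ZZ B$ is minimal there, so there are only finitely many such conjugates. Localization therefore gives a non-zero $Q$-homomorphism $A\to\bigoplus A_{\fq'}$, where $\fq'$ runs over the conjugates of $\fq$. The target is induced from the stabilizer of $\fq$. By Lemma \ref{induced}, $\fq$ has finitely many conjugates.

Let $A_0$ be a finitely generated $\ZZ B$-submodule which generates $A$. Each minimal prime of $A$ is conjugate to one of $A_0$, so there are finitely many in all. Their intersection is $Q$-invariant and some power of it annihilates $A_0$. That power annihilates $A$.
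\end{proof}

Call $Q$ \emph{reduced} if it is torsion-free, $Q'$ is nilpotent, and every element with finitely many conjugates is central. Every virtually polycyclic group has a reduced subgroup of finite index, and subgroups of finite index in reduced groups are reduced. For reduced $Q$ we write $F$ for the Fitting subgroup, $W$ for the centre of $F$, and $Z$ for the centre of $Q$. Thus $Q'\le F$ and $Z\le W$. These three subgroups are unchanged on passing to a subgroup of finite index which contains $F$.

\begin{defin}
Let $Q$ be reduced. We call $A$ \emph{pure} if it is non-zero, $\alpha(Q;A)\le1/2$, and all non-zero elements of $A$ have the same annihilator $\fp$ in $\ZZ W$, where $\fp$ is a prime ideal with $W\cap(1+\fp)=1$.
\end{defin}

\begin{lemma}\label{abelian}
Let $A$ be pure and put $\fz=\fp\cap\ZZ[Z]$. If $B\ge W$ is an abelian normal subgroup of $Q$, then some $a\in A$ has annihilator $\fz\ZZ B$ in $\ZZ B$.
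\end{lemma}
\begin{proof}
Let $\fq$ be minimal in the support of $A$ over $\ZZ B$. It is the annihilator of some $a\neq0$, so $\fq\cap\ZZ W=\fp$. By Lemma \ref{support} its stabilizer $Q_0$ has finite index.

The subgroup $B\cap(1+\fq)$ is normal in $F\cap Q_0$ and meets $W$ trivially. The centre of $F\cap Q_0$ lies in $W$, because $F$ is torsion-free nilpotent. Hence $B\cap(1+\fq)=1$. The elements of $B$ with finite $Q_0$-orbits are those of $Z$, and (R3) gives $\fq=\fz\ZZ B$.
\end{proof}

\section{Modules for nilpotent groups of class at most 3}\label{three}

\subsection{Crossed products with free abelian groups}
The following lemma is implicit in the theory of trailing coefficient modules of Brookes and Groves \cite{BG1}. The compactness argument in its proof comes from \cite{BS}.

\begin{lemma}\label{trailing}
Let $D$ be a division ring, $T$ a free abelian group of finite rank, and $I$ a proper right ideal of a crossed product $D*T$. There is a decomposition $T=S\times B$ such that $I\cap D*S=0$ and $D*B$ has a non-zero module of finite dimension over $D$.
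\end{lemma}
\begin{proof}
We use induction on the rank. If $(D*T)/I$ has finite dimension, take $S=1$ and $B=T$. Suppose that it does not. We claim that there is a non-zero homomorphism $\chi\colon T\to\mathbb R$ for which $I$ contains no element $1+\beta$ with $\chi>0$ on the support of $\beta$.

If the claim fails, identify $T$ with $\ZZ^r$ in Euclidean space and use the compactness of the unit sphere. We get $\varepsilon>0$ and finitely many $1+\beta_i\in I$ such that each unit vector has inner product at least $\varepsilon$ with every point of the support of some $\beta_i$. Given $t\neq0$ in $T$, apply this to $-t/|t|$ and multiply $1+\beta_i$ on the right by the basis element indexed by $t$. Modulo $I$, that basis element becomes a $D$-linear combination of those indexed by points $s+t$ with
\[
|s+t|^2\le|t|^2-2\varepsilon|t|+\kappa ,
\]
where $\kappa$ is a constant. So $(D*T)/I$ is spanned by the basis elements in a ball. This contradiction proves the claim.

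Write $T=T_0\times T_1$ with $T_0=\ker\chi$. For each $\lambda\in I$ with $\chi\ge0$ on its support, let $\lambda_0$ be the part of $\lambda$ supported on $T_0$. These elements $\lambda_0$ form a right ideal $I_0$ of $D*T_0$, which is proper by the choice of $\chi$. The inductive hypothesis gives a decomposition $T_0=S_0\times B$ for $I_0$. Put $S=S_0\times T_1$.

Suppose that $0\ne\lambda\in I\cap D*S$. Multiplying on the right by an element of $T_1$, we may assume that the least value of $\chi$ on the support of $\lambda$ is zero. Then $\lambda_0$ is a non-zero element of $I_0\cap D*S_0$, which is impossible.
\end{proof}

\subsection{Determinants}
For the rest of this section $Q$ is torsion-free nilpotent of class at most 3 and $A$ is pure. Thus $F=Q$ and $W=Z$, and $Z$ embeds in the unit group of the domain $R=\ZZ[Z]/\fp$. Let $V$ be the isolator of $Q'Z$. It is abelian, it lies in the second centre $Z_2$ of $Q$, and it is centralized by $Z_2$.

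Every subgroup $H\ge V$ is normal. Put $\Lambda_H=\ZZ H/\fp\ZZ H=R*(H/Z)$. This is a Noetherian domain; let $D_H$ be its division ring of fractions. For $H\le B\le Q$, inverting the non-zero elements of $\Lambda_H$ in $\Lambda_B$ gives a crossed product $D_H*(B/H)$.

\begin{lemma}\label{det}
Let $V\le H\le B\le Q$ with $[H,B]\le Z$. Each $D_H*(B/H)$-module $M$ of finite dimension $n\ge1$ over $D_H$ determines a homomorphism $\delta_M\colon B/Z\to H/Z$, depending only on the isomorphism class of $M$, with the following properties.
\begin{enumerate}[(i)]
\item $\delta_M(x)=x^n$ for $x\in H/Z$.
\item If $M$ lies in a $D_H*(Q/H)$-module and $g\in Q$, then $\delta_{Mg}(x^g)=\delta_M(x)^g$ for $x\in B/Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a bi-invariant total order on the torsion-free nilpotent group $Q/Z$. Send each non-zero element of $\Lambda_H$ to the least element of its support in $H/Z$. This map is multiplicative, so it extends to a homomorphism $D_H^\times\to H/Z$. Since $H/Z$ is abelian, we can compose with the Dieudonn\'e determinant to get a homomorphism $\nu\colon\mathrm{GL}_n(D_H)\to H/Z$. By the invariance of the order, $\nu$ commutes with conjugation by $Q$. In particular $\nu(X^b)=\nu(X)$ for $b\in B$.

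Choose a basis $e_1,\dots,e_n$ of $M$, and define matrices $m(b)$ for $b\in B$ by $e_jb=\sum_ie_im_{ij}(b)$. Then $m(bb')=m(b')\,m(b)^{b'}$, and a change of basis replaces $m(b)$ by $X^{-1}m(b)X^b$. So $b\mapsto\nu(m(b))$ is a homomorphism which does not depend on the basis. For $b\in H$ the matrix $m(b)$ is diagonal with all entries $b$. This shows that the homomorphism factors through $B/Z$ and proves (i). For (ii), note that the matrix of $b^g$ in the basis $e_1g,\dots,e_ng$ of $Mg$ is $m(b)^g$.
\end{proof}

\subsection{The inequality}
\begin{prop}\label{half}
There is a subgroup $S\ge V$ with $h(S/V)\ge\frac12h(Q/V)$ such that $A$ is not a torsion $\Lambda_S$-module.
\end{prop}
\begin{proof}
By Lemma \ref{abelian}, some $a\in A$ has non-zero image in $A\otimes_{\Lambda_V}D_V$. Apply Lemma \ref{trailing} to the annihilator of this image in $D_V*(Q/V)$. We get a decomposition $Q/V=S/V\times B/V$ such that $A$ is not torsion over $\Lambda_S$, together with a non-zero module $M_0$ for $D_V*(B/V)$ of finite dimension over the field $D_V$. One of $S/V$ and $B/V$ has at least half the rank of $Q/V$. So it suffices to find a subgroup $H$ of finite index in $B$, containing $V$, such that $A$ is not torsion over $\Lambda_H$.

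We draw two conclusions from the existence of $M_0$. First, Lemma \ref{det} applies to $V\le B$. The homomorphism $\delta_{M_0}$ is injective on $V/Z$ and is trivial on the derived group of $B/Z$, which lies in $V/Z$. Thus $B/Z$ is abelian. Second, the subgroup $B_0=B\cap Z_2$ acts $D_V$-linearly on $M_0$. A commutator of two elements of $B_0$ lies in $Z$, so it acts as a scalar of determinant 1. It therefore has finite order, and so is trivial. Thus $B_0$ is abelian, and by Lemma \ref{abelian} the module $A$ is not torsion over $\Lambda_{B_0}$.

Let $H$ be maximal among the subgroups between $B_0$ and $B$ for which $A$ is not torsion over $\Lambda_H$. Suppose that some $b\in B$ has infinite order modulo $H$, and put $H_1=\langle H,b\rangle$. The $D_H*(Q/H)$-module $A\otimes_{\Lambda_H}D_H$ is non-zero and finitely generated, so it has a simple quotient $L$. The natural map $A\to L$ is non-zero.

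By the maximality of $H$, each element of $A$ is annihilated by a non-zero element of the skew Laurent polynomial ring $D_H*(H_1/H)$. Hence $L$ contains a simple $D_H*(H_1/H)$-submodule $M$ of finite dimension over $D_H$. Now $L=\sum_{g\in Q}Mg$ is the direct sum of its homogeneous components over $D_H*(H_1/H)$, and $Q$ permutes these transitively. So $L$ is induced from the stabilizer $Q_0$ of the component containing $M$. By Lemma \ref{induced}, $Q_0$ has finite index.

Since $B/Z$ is abelian, Lemma \ref{det} gives a homomorphism $\delta_M\colon H_1/Z\to H/Z$. For $g\in Q_0$ we have $Mg\cong M$, so $\delta_M$ commutes with conjugation by $Q_0$. By part (i) of the lemma, its kernel is infinite cyclic and meets $H/Z$ trivially. A generator of the kernel has finitely many conjugates in the torsion-free nilpotent group $Q/Z$, and so is central there. It therefore lies in $B_0/Z\le H/Z$, a contradiction. Thus $H$ has finite index in $B$.
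\end{proof}

\begin{cor}\label{class}
If $Q$ is not abelian, then it has class 2 and $\alpha(Q;A)=1/2$.
\end{cor}
\begin{proof}
Put $f=h(V/Z)$ and $r=h(Q/V)$. Proposition \ref{half} and Corollary \ref{central}, with $C=Z$, give
\[
\frac12\ge\alpha(Q;A)\ge\frac{f+r/2}{f+r}.
\]
So $f=0$ and equality holds throughout. As $Q/Z$ is torsion-free, $V=Z$.
\end{proof}

\section{Proof of the Theorem}\label{proof}

\subsection{Proof of Theorem \ref{modules}}
Put $c=3$ in case (i) and $c=2$ in case (ii). Call a module \emph{good} if $\gamma_c$ of some subgroup of finite index acts nilpotently on it. Suppose that $A$ satisfies the hypothesis and is not good, and that $h(Q)$ is as small as possible. Then:
\begin{quote}
$(*)$ If $Q_0$ has finite index in $Q$ and $\bar A$ is a $\ZZ Q_0$-quotient of $A$ on which an infinite normal subgroup of $Q_0$ acts trivially, then $\bar A$ is good.
\end{quote}
Passing to a subgroup of finite index, we may assume that $Q$ is reduced and that $h(\gamma_c(Q))$ is least possible among subgroups of finite index. So $\gamma_c(Q_1)$ has finite index in $\gamma_c(Q)$ whenever $Q_1$ has finite index in $Q$. Since $A$ is not good, $\gamma_c(Q)\ne1$. All these properties pass to subgroups of finite index.

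\medskip\noindent\emph{Reduction to a pure module.}
Apply Lemma \ref{support} to $W$. After passing to a subgroup of finite index containing $F$, we may assume that each of the minimal primes is $Q$-invariant. Let $\fp$ be one of them and let $\mathfrak b$ be any ideal of $\ZZ W$. Since $F$ centralizes $W$, the $F$-module $A\mathfrak b/A\mathfrak b\fp$ is a quotient of a finite direct sum of copies of $A/A\fp$. Now $\gamma_c(Q)\le F$, and a product of minimal primes annihilates $A$. So $A$ would be good if all the modules $A/A\fp$ were good.

Choose $\fp$ so that $A/A\fp$ is not good. The torsion-free normal subgroup $W\cap(1+\fp)$ acts trivially on $A/A\fp$, so it is trivial by $(*)$. The localization $A_\fp$ is non-zero and is annihilated by a power of $\fp$. Hence $A/A\fp$ is not a torsion $\ZZ W/\fp$-module, and its quotient by the torsion submodule is pure. We replace $A$ by this quotient. The bound on the exponent and property $(*)$ are retained; we no longer need to know that $A$ is not good. Put $\fz=\fp\cap\ZZ[Z]$. By Lemma \ref{abelian}, $\fp=\fz\ZZ W$.

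\medskip\noindent\emph{The choice of $V$.}
If $Z\ne1$, put $V=Z$. If $Z=1$, pass to a subgroup of finite index containing $F$ which has a plinth $V\le W$. In both cases put
\[
R=\ZZ V/\fz\ZZ V,\qquad \Gamma=\gamma_c(Q),\qquad E=\Gamma V .
\]
Then $A$ is a torsion-free $R$-module and $V$ is central in $E$. For each non-zero $\mu\in R$, some maximal ideal of $R$ contains no conjugate of $\mu$. This is clear if $V=Z$. In the other case $R$ is $\ZZ V$ or $\Fp V$, and it is Lemma \ref{plinth}.

\medskip\noindent\emph{The group $E/V$ is finite.}
Let $A_0$ be a non-zero finitely generated $\ZZ E$-submodule of $A$. We show first that it has finite rank over $R$. Choose a maximal ideal $\fm$ as in Lemma \ref{generic}. It has finite index in $R$, so its stabilizer $Q_0$ has finite index in $Q$. The kernel $V_0$ of $V\to(R/\fm)^\times$ is an infinite normal subgroup of $Q_0$ which acts trivially on $A/A\fm$. By $(*)$, some $\gamma_c(Q_1)$, with $Q_1$ of finite index in $Q_0$, acts nilpotently on $A/A\fm$.

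The subgroup $\gamma_c(Q_1)V_0$ has finite index in $E$ and acts nilpotently on $A/A\fm$, which is annihilated by a prime number. So every finitely generated $\ZZ E$-submodule of $A/A\fm$ is finite. In particular $A_0/A_0\fm$ is finite, and Lemma \ref{generic} shows that $A_0$ has finite rank.

Next we show that $\Gamma$ is abelian. If not, the normal subgroup $\Gamma'$ of $F$ contains an element $w\ne1$ of $W$. Let $K$ be an algebraic closure of the field of fractions of $R$. Then $\Gamma$ acts linearly on the finite-dimensional space $A_0\otimes_RK$ and preserves each eigenspace of $w$. On an eigenspace $w$ has determinant 1, so the eigenvalue is a root of unity. Hence $w^n-1$ annihilates a non-zero element of $A_0$ for some $n\ge1$. This contradicts purity.

Thus $B=\Gamma W$ is an abelian normal subgroup. Take $a$ as in Lemma \ref{abelian}. The module $a\ZZ E\cong\ZZ E/\fz\ZZ E$ is free over $R$ of rank $|E:V|$. Applying the first part of the argument to it, we conclude that $E/V$ is finite.

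\medskip\noindent\emph{The case $Z\ne1$.}
Here every element of $\Gamma$ has a non-zero power in $Z$. Roots are unique in $F$, so an element of $F$ with such a power is itself central in $Q$. Hence $\Gamma\le Z$, and $Q$ is nilpotent of class exactly $c$. By Corollary \ref{class}, $c=2$ and $\alpha(Q;A)=1/2$. This contradicts the hypothesis of (ii).

\medskip\noindent\emph{The case $Z=1$.}
Now no non-trivial element of $Q$ has finitely many conjugates. The group $Q/V$ is finite-by-nilpotent, so there is a subgroup $Q_0\ge V$ of finite index with $Q_0/V$ torsion-free nilpotent. Put $C=C_{Q_0}(V)$. We claim that $C=V$.

Otherwise there is $x\in C\smallsetminus V$ with $xV$ central in $Q_0/V$. Then $B=\langle x,V\rangle$ is a free abelian normal subgroup of $Q_0$ of rank $h(V)+1$. The map $y\mapsto[x,y]$ induces a homomorphism $C/V\to V$ which commutes with conjugation by $Q_0$. So $Q_0$ acts nilpotently on its image. Since $Q_0$ fixes no non-trivial element of $V$, the image is trivial. Thus $Q_0$ acts on $B$ through the abelian group $Q_0/C$.

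Choose $g\in Q_0\smallsetminus C$. The endomorphism $g-1$ of $B$ has image in $V$, and it is injective on $V$ because $V$ is a plinth. Its kernel is therefore an infinite cyclic normal subgroup of $Q_0$. A generator of this kernel has finitely many conjugates in $Q$, which is impossible. The claim follows.

By \eqref{dirichlet} we now have $h(Q/V)<h(V)$. Corollary \ref{central}, applied to the trivial central subgroup and $S=V$, gives $\alpha(Q;A)\ge h(V)/h(Q)>1/2$. This last contradiction proves Theorem \ref{modules}.\qed

\subsection{The Theorem and Corollary \ref{fitting}}
Let $\tilde G$ and $G$ be as in the Theorem. The hypotheses pass to subgroups of finite index. So we may assume that $G$ has a nilpotent normal subgroup $N$ such that $Q=G/N$ is poly-$\ZZ$ and $Q'$ is nilpotent. By Proposition \ref{wilson} and Theorem \ref{modules}, there is a subgroup $Q_0$ of finite index such that $\gamma_3(Q_0)$ acts nilpotently on $N/N'$.

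Let $G_0$ and $L$ be the preimages in $G$ of $Q_0$ and $\gamma_3(Q_0)$. Both $N$ and $L/N'$ are nilpotent, so $L$ is nilpotent by Hall's criterion (see \cite[\S 1.2]{LR}). As $G_0/L$ is nilpotent of class at most 2, the Theorem is proved.\qed

\medskip
For Corollary \ref{fitting}, let $G$ be finitely presented with virtually polycyclic Fitting quotient. The Fitting subgroup is the normal closure of a finite set. It is therefore a product of finitely many nilpotent normal subgroups, and so is nilpotent. In particular $G$ is amenable. The Theorem gives a normal subgroup $G_0$ of finite index with $\gamma_3(G_0)$ nilpotent, and then $\gamma_3(G_0)$ lies in the Fitting subgroup. This proves one implication. The other is the theorem of \cite{GS}; in the abelian case one can use a direct power of $\ZZ^2\rtimes\ZZ$, where $\ZZ$ acts by a hyperbolic matrix.\qed

\subsection{Corollary \ref{betti}}
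It suffices to treat a subgroup of finite index in $G$, so let $N$ and $Q$ be as in the proof of the Theorem, and put $A=N/N'$. Let $H$ have finite index in $G$, with image $U$ in $Q$. Since $N$ is nilpotent, the map $H_1(H\cap N;\QQ)\to H_1(N;\QQ)$ is an isomorphism. Hence
\[
\dim H_1(H;\QQ)\le h(Q)+\dim(A\otimes_{\ZZ U}\QQ).
\]
Let $\mathcal X$ be the set of isomorphism classes of irreducible complex representations $X$ of $Q$ with finite image and with $\Hom_Q(A,X)\ne0$. By Frobenius reciprocity the last term above is at most $\sum_{X\in\mathcal X}\dim X\cdot\dim\Hom_Q(A,X)$. In view of Proposition \ref{wilson}, it is enough to prove that $\mathcal X$ is finite whenever $\alpha(Q;A)\le1/2$.

Suppose that this fails, with $h(Q)$ as small as possible. The set $\mathcal X$ remains infinite on passing to a subgroup of finite index. So by Theorem \ref{modules} we may assume that $\gamma_3(Q)$ acts nilpotently on $A$. It then acts trivially on each $X\in\mathcal X$. Factor it out, replacing $A$ by the corresponding module of coinvariants, and pass again to a subgroup of finite index. We may now assume that $Q$ is a non-trivial torsion-free nilpotent group of class at most 2.

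The central characters of the members of $\mathcal X$ are torsion points of the torus $\Hom(Z,\mathbb C^\times)$. By Laurent's theorem \cite{La}, the Zariski closure of a set of torsion points is a finite union of torsion cosets of subtori. If the closure here were proper, there would be finitely many non-trivial elements of $Z$ such that each $X\in\mathcal X$ is trivial on one of them. Infinitely many $X$ would then factor through a single quotient $Q/\langle z\rangle$ with $1\neq z\in Z$, against the minimality of $h(Q)$. So the central characters are Zariski dense.

It follows that no non-zero element of $\ZZ[Z]$ annihilates $A$. As $A$ is finitely generated and $Z$ is central, $A$ is not a torsion $\ZZ[Z]$-module. Its quotient by the torsion submodule is pure, with $\fp=0$. Proposition \ref{half} gives a normal subgroup $S\ge Z$ with $h(S/Z)\ge\frac12h(Q/Z)$ and an element of this quotient whose annihilator in $\ZZ S$ is zero. Corollary \ref{central}, applied to the trivial central subgroup, now yields
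\[
\alpha(Q;A)\ge\frac{h(Z)+\frac12h(Q/Z)}{h(Z)+h(Q/Z)}>\frac12 .
\]
This contradiction proves Corollary \ref{betti}.\qed

\begin{thebibliography}{99}
\bibitem{AB} K. Ardakov and K. A. Brown, \emph{Ring-theoretic properties of Iwasawa algebras: a survey}, Doc. Math., Extra Vol. Coates (2006), 7--33.
\bibitem{BS} R. Bieri and R. Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. (3) \textbf{41} (1980), 439--464.
\bibitem{BK} M. R. Bridson and D. H. Kochloukova, \emph{The virtual first Betti number of soluble groups}, Pacific J. Math. \textbf{274} (2015), 497--510.
\bibitem{Br} C. J. B. Brookes, \emph{Crossed products and finitely presented groups}, J. Group Theory \textbf{3} (2000), 433--444.
\bibitem{BG1} C. J. B. Brookes and J. R. J. Groves, \emph{Modules over crossed products of a division ring by an abelian group I}, J. Algebra \textbf{229} (2000), 25--54.
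\bibitem{BG2} C. J. B. Brookes and J. R. J. Groves, \emph{Representations of the quantum torus and applications to finitely presented groups}, arXiv:0711.2466.
\bibitem{BRW} C. J. B. Brookes, J. E. Roseblade and J. S. Wilson, \emph{Exterior powers of modules for group rings of polycyclic groups}, J. London Math. Soc. (2) \textbf{56} (1997), 231--244.
\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.
\bibitem{Er} M. Ershov, \emph{Kazhdan quotients of Golod--Shafarevich groups}, with appendices by A. Jaikin-Zapirain, Proc. London Math. Soc. (3) \textbf{102} (2011), 599--636.
\bibitem{GS} J. R. J. Groves and R. Strebel, \emph{Fitting quotients of finitely presented abelian-by-nilpotent groups}, arXiv:1112.0367.
\bibitem{GW} J. R. J. Groves and J. S. Wilson, \emph{Finitely presented metanilpotent groups}, J. London Math. Soc. (2) \textbf{50} (1994), 87--104.
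\bibitem{Ja} A. V. Jategaonkar, \emph{Integral group rings of polycyclic-by-finite groups}, J. Pure Appl. Algebra \textbf{4} (1974), 337--343.
\bibitem{La} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.
\bibitem{LR} J. C. Lennox and D. J. S. Robinson, \emph{The theory of infinite soluble groups}, Oxford University Press, 2004.
\bibitem{MR} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian rings}, Wiley, 1987.
\bibitem{Pa} D. S. Passman, \emph{The algebraic structure of group rings}, Wiley, 1977.
\bibitem{Ro73} J. E. Roseblade, \emph{Group rings of polycyclic groups}, J. Pure Appl. Algebra \textbf{3} (1973), 307--328.
\bibitem{Ro76} J. E. Roseblade, \emph{Applications of the Artin--Rees lemma to group rings}, Symposia Math. \textbf{17} (1976), 471--478.
\bibitem{Ro78} J. E. Roseblade, \emph{Prime ideals in group rings of polycyclic groups}, Proc. London Math. Soc. (3) \textbf{36} (1978), 385--447.
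\bibitem{Wi} J. S. Wilson, \emph{Finite presentations of pro-$p$ groups and discrete groups}, Invent. Math. \textbf{105} (1991), 177--183.
\bibitem{Ze} E. Zelmanov, \emph{On groups satisfying the Golod--Shafarevich condition}, New horizons in pro-$p$ groups, Birkh\"auser, 2000, pp.~223--232.
\end{thebibliography}
\end{document}
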